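\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ball}{\mathbf B}
\newcommand{\one}{\mathbf 1}
\renewcommand{\tilde}{\widetilde}
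\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}

\title{Equidistribution of individual Noether--Lefschetz divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Hodge generic subvariety of an orthogonal Shimura variety, which is either compact of dimension at least $2$ or of dimension at least $4$. We prove that \emph{every} sequence of distinct irreducible components of the Noether--Lefschetz locus of $X$ is equidistributed with respect to the Chern form of the Hodge bundle. This was known for the sum of all the components of a given discriminant, and for single components when $X$ is the Shimura variety itself. It follows that each non-empty open subset of $X$ meets all but finitely many components, and that all but finitely many of them are ample when $X$ is smooth and compact.

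These results come from a classification, in the spirit of Ratner's theorem, of the invariant transverse measures of a foliation which is not homogeneous. The monodromy group is not assumed to be arithmetic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hodge locus of a polarized variation of Hodge structure over a variety $X$ is cut out, through the period map, by locally homogeneous subvarieties of a quotient $\Gamma\backslash\D$. Tayou and Tholozan \cite{TT} proved that if a sequence of such subvarieties is equidistributed, then so are their transverse intersections with $X$. An intersection of this kind may, however, break up into many irreducible components. These components are the special subvarieties of $X$. In general they are not homogeneous, and a theorem about their sum does not describe any one of them.

\begin{question}
Are the special subvarieties of positive dimension of $X$ equidistributed when they are taken one at a time?
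\end{question}

When $X$ is a Shimura variety, this is the subject of the theorem of Clozel and Ullmo \cite{CU}, which rests on Ratner's theory. We answer the question for Noether--Lefschetz divisors in variations of K3 type, over bases which carry no homogeneous structure.

Let $\mathbf k\subset\R$ be a totally real number field, for instance $\Q$. Let $(V_{\mathbf k},B)$ be a quadratic space over $\mathbf k$ such that $V=V_{\mathbf k}\otimes_{\mathbf k}\R$ has signature $(n,2)$ with $n\geq3$, and which is definite at the other real places. The elements of $V_{\mathbf k}$ will be called \emph{rational}. Let $\D$ be a connected component of
\[\{[\zeta]\in\PP(V_\C)\mid B(\zeta,\zeta)=0,\ B(\zeta,\bar\zeta)<0\},\]
let $\Gamma\subset\SO(V)^\circ$ be a neat arithmetic subgroup, and set $S=\Gamma\backslash\D$. The Hodge bundle $\cL$, with fiber $\C\zeta$, has a positive Chern form $\omega$ and extends to an ample bundle on the Baily--Borel compactification of $S$. For a subvariety $Z\subset S$, we denote by $\overline Z$ its closure in this compactification and by $\deg Z$ the degree of $\cL$ on $\overline Z$. By \cite{Mum}, it equals $\int_Z\omega^{\dim Z}$.

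A rational vector $v$ with $B(v,v)>0$ is a Hodge class along $\D_v=\D\cap\PP(v^\perp_\C)$, whose image in $S$ is a divisor $S_v$. If $X\subset S$ is irreducible and Hodge generic, we call \emph{Noether--Lefschetz divisor} of $X$ any irreducible component of some $X\cap S_v$. Our main result is the following.

\begin{theorem}\label{main}
Let $X\subset S$ be an irreducible Hodge generic subvariety of dimension $d\geq2$. Assume that $\overline X\setminus X$ is empty or has codimension at least $3$ in $\overline X$. Let $(Z_k)$ be any sequence of pairwise distinct Noether--Lefschetz divisors of $X$. Then, for every smooth form $\alpha$ of type $(d-1,d-1)$ with compact support on $S$,
\[\frac1{\deg Z_k}\int_{Z_k}\alpha\ \underset{k\to\infty}{\longrightarrow}\ \frac1{\deg X}\int_X\omega\wedge\alpha~.\]
\end{theorem}

The Baily--Borel boundary has dimension at most $1$, so the assumption on $\overline X$ always holds when $d\geq4$. It also always holds when $\mathbf k\neq\Q$, since $S$ is then compact. The condition $d\geq2$ is necessary, because on a curve the components are points.

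\begin{remark}
We do not treat non-compact surfaces, nor threefolds whose boundary is a curve. The question also remains open for special subvarieties of higher codimension, such as the Noether--Lefschetz components of families with $h^{2,0}\geq2$.
\end{remark}

\subsection{Rigidity of the Noether--Lefschetz foliation}
Theorem \ref{main} reduces to the case of a smooth projective surface $Y$ with a generically finite map to $S$ whose image is Hodge generic. The \emph{real} Hodge classes of norm one form a sphere bundle $M\to Y$. By following a class along the curve where it remains a Hodge class, one defines a singular foliation of $M$ by Riemann surfaces. The Noether--Lefschetz curves lift to closed leaves. The invariant volume of the quadric $\{B(v,v)=1\}$ defines a foliation cycle, which we call the \emph{Haar cycle}. Its projection to $Y$ is the pull-push form of \cite{TT}. We refer to Section \ref{s:foliation} for the definitions.

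\begin{theorem}\label{classification}
Every cycle of the Noether--Lefschetz foliation which gives no mass to the algebraic leaves is a multiple of the Haar cycle.
\end{theorem}

No Lie group acts along the leaves, so unipotent dynamics is not available. The proof has three parts. Hodge theory and the Ax--Schanuel theorem show that the holonomy is Zariski dense in a measurable sense. An exponential drift argument then shows that the transverse measure is absolutely continuous. Finally, the Haar cycle is ergodic, because the transverse derivative of an invariant function behaves like a holomorphic section of a negative line bundle.

\subsection{Applications}
After adding a level structure, Theorem \ref{main} applies to every Hodge generic subvariety of dimension at least $4$ of the period spaces of polarized K3 surfaces, of polarized hyperk\"ahler manifolds and of cubic fourfolds. We record two consequences.

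\subsubsection{Density}
The union of all the Noether--Lefschetz divisors is classically known to be dense. In fact, any infinite collection of them is already dense.

\begin{corollary}\label{density}
Let $X$ be as in Theorem \ref{main}. Every non-empty subset of $X$ which is open for the analytic topology meets all but finitely many Noether--Lefschetz divisors.
\end{corollary}

\subsubsection{Positivity}
The normal bundle of $\D_v$ in $\D$ is negative. Nevertheless, we have the following.

\begin{corollary}\label{ample}
Let $X\subset S$ be a smooth connected compact Hodge generic subvariety of dimension at least $2$. Then all but finitely many Noether--Lefschetz divisors of $X$ are ample. If $X$ is a surface, then $Z_k^2\sim(\deg Z_k)^2/\deg X$ along any sequence of distinct Noether--Lefschetz curves.
\end{corollary}

\subsection{Related work}
The equidistribution of the full intersections $X\cap S_v$ is due to Tayou \cite{Tay} when $X$ is a curve, and to Tayou--Tholozan \cite{TT} in general. The density of the whole typical Hodge locus is studied by Baldi--Klingler--Ullmo \cite{BKU}, Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES}. To our knowledge, earlier equidistribution results for single special subvarieties all concern locally homogeneous ones, see \cite{MS,CU} and, for general variations, \cite{Chen,RU}. The finiteness of the set of Shimura curves of negative self-intersection on a Shimura surface was proved in this way by M\"oller--Toledo \cite{MT} and Koziarz--Maubon \cite{KM}. Corollary \ref{ample} extends it to surfaces which are not locally symmetric.

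The exponential drift was invented by Benoist and Quint \cite{BQ}, and Section \ref{ss:drift} adapts their argument. It was extended to random diffeomorphisms in \cite{BRH,BEFR1,BEFR2}. Our holonomy maps are only locally defined, and we give a direct proof instead of using these results. Section \ref{ss:lyapunov} follows the martingale method of Furstenberg and Guivarc'h--Raugi \cite{GR}. The use of subharmonicity to control measurable flat objects is modelled on Filip's work \cite{Fil}. The idea that expansion of cotangent vectors makes invariant functions regular appears in the work of DeWitt--Dolgopyat \cite{DD}, see also \cite{DDZ}. The Thom form of Section \ref{s:ergodic} is a variant of that of Kudla--Millson \cite{KuM}.

\subsection{Organization of the paper}
Section \ref{s:foliation} defines the foliation and proves the density of its holonomy. Section \ref{s:ac} establishes absolute continuity, in the general setting of pseudogroups of isometries of a quadric. Section \ref{s:ergodic} proves ergodicity and Theorem \ref{classification}. In Section \ref{s:applications}, we show that closed leaves cannot concentrate along a curve, and we deduce Theorem \ref{main} and its corollaries.

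\section{The Noether--Lefschetz foliation}\label{s:foliation}

In this section, we define the foliation and its cycles, and we extract from Hodge theory the property of the holonomy that will be used in Section \ref{s:ac}. We set $\cQ=\{v\in V\mid B(v,v)=1\}$ and $H_v=\SO(v^\perp)^\circ$ for $v\in\cQ$. The compact duals of $\D$ and $\D_v$ are smooth quadrics, denoted by $\check\D$ and $\check\D_v$. We recall that the $\Gamma$-orbit of a rational vector is closed and discrete in $V$.

\subsection{Hodge norms}
A point $[\zeta]\in\D$ defines a Hodge structure of weight $0$ on $V$, with $V^{1,-1}=\C\zeta$. Write $v=v^++v^-$, where $v^+$ has type $(0,0)$ and $v^-$ lies in the plane spanned by $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$. The Hodge norm is given by $\|v\|^2=B(v^+,v^+)-B(v^-,v^-)$.

Each $v\in V$ defines a holomorphic section $\sigma_v=B(v,\cdot)$ of $\cL^{-1}$. We normalize the metric of $\cL^{-1}$ by $|\sigma_v|^2=2\|v^-\|^2$ and denote by $\nabla$ its Chern connection. We use $dd^c=\frac i{2\pi}\partial\bar\partial$. For a $(1,0)$-form $\alpha$, possibly with values in a Hermitian line bundle, we set $\{\alpha\}=\{\bar\alpha\}=\frac i{2\pi}\alpha\wedge\bar\alpha\geq0$. Then
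\begin{equation}\label{basic}
\|v\|^2=B(v,v)+|\sigma_v|^2,\qquad dd^c\log|\sigma_v|^2=\omega+[\Div\sigma_v],\qquad\{\nabla\sigma_v\}\leq4\|v^+\|^2\omega~.
\end{equation}
To check the inequality, normalize $B(\zeta,\bar\zeta)=-2$. On a tangent vector $\dot\zeta\in V^{0,0}$, the forms $\omega$ and $\{\nabla\sigma_v\}$ take the values $\frac12\|\dot\zeta\|^2$ and $2|B(v,\dot\zeta)|^2$, up to a common factor.

We call \emph{tensor representation} a subrepresentation $R$ of some $V^{\otimes k}$. It inherits a Hodge structure and a Hodge norm at each point of $\D$.

\begin{lemma}\label{psh}
Let $w\neq0$ be a vector in a tensor representation. Then $\log\|w\|^2$ is plurisubharmonic on $\D$. If it is harmonic along an irreducible curve, then the Hodge components of $w$ are constant along this curve.
\end{lemma}

\begin{proof}
A tangent vector at $y\in\D$ is an element $A\in\mathfrak{so}(V)$ which is self-adjoint for the Hodge norm. The second derivative of $\log\|w\|^2$ along the corresponding geodesic is
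\[4\left(\|Aw\|^2\|w\|^2-\langle Aw,w\rangle^2\right)/\|w\|^4\geq0~.\]
The Levi form is, up to a positive constant, the sum of these quantities for $A$ and $JA$, where $J$ is the complex structure. If it vanishes, then $w$ is an eigenvector of $A$ and $JA$. It is therefore killed by the nilpotent operators $A\pm iJA$. These are homogeneous for the Hodge grading, so they kill each Hodge component of $w$. If $\Pi$ is the projector onto a Hodge summand, the derivative of $\Pi w$ in the direction $A$ is thus $[A,\Pi]w=0$.
\end{proof}

\subsection{Leaves}\label{ss:leaves}
From now on and until Section \ref{ss:slicing}, $Y$ is a smooth connected projective surface with a K\"ahler form $\kappa$, and $f:Y\to S$ is a generically finite morphism with Hodge generic image. Let $\Delta\subset\Gamma$ be the image of $\pi_1(Y)$. It is infinite, and the connected algebraic monodromy group is normal in the derived Mumford--Tate group \cite{And}, which is almost simple over $\Q$. Hence $\Delta$ is Zariski dense in $\SO(V)$.

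Let $\tilde Y\to Y$ be the Galois cover with group $\Delta$. We pull back $\cL$, $\omega$ and $\sigma_v$ by the period map $\tilde Y\to\D$ without changing notation. As $\Delta$ acts irreducibly, $\sigma_v$ is not identically zero on $\tilde Y$ when $v\neq0$. We denote its zero set by $Z(v)$, and we put
\[\tilde M=\{(x,v)\in\tilde Y\times\cQ\mid\sigma_v(x)=0\},\qquad\tilde M^\circ=\{(x,v)\in\tilde M\mid\nabla\sigma_v(x)\neq0\}~.\]
Their quotients by $\Delta$ are denoted by $M$ and $M^\circ$. The manifold $M$ is a sphere bundle over $Y$, and it is compact and connected. Above a point where $f$ is an immersion, $M\setminus M^\circ$ consists of the unit vectors orthogonal to a complex plane of $V^{0,0}$, so it has real codimension at least $2$ in the fiber.

A \emph{leaf} is a subset $C\times\{v\}$ of $\tilde M$, also written $(C,v)$, where $C$ is an irreducible component of $Z(v)$. It is \emph{algebraic} if $C$ projects into an algebraic curve of $Y$, and \emph{multiple} if $\nabla\sigma_v$ vanishes along $C$. The projection $\tilde M^\circ\to\cQ$ is a submersion. The connected components of its fibers are the non-multiple leaves, each with a discrete set removed.

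\begin{lemma}\label{leaves}
\begin{enumerate}
\item Only countably many irreducible algebraic curves of $Y$ are images of leaves.
\item If $(C,v)$ is not algebraic, then the image of $C$ is Zariski dense in $\check\D_v$.
\item Only countably many non-algebraic leaves are multiple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $(C,v)$ is algebraic, the stabilizer of $C$ in $\Delta$ preserves the non-zero proper subspace $\{u\in V\mid C\subset Z(u)\}$. So the normalization of the image of $C$ does not have Zariski dense monodromy. If there were uncountably many such curves, some of them would form a Zariski dense set of members of an irreducible algebraic family covering $Y$. After normalizing the family and shrinking its base, we get a smooth fibration whose total space has Zariski dense monodromy. The monodromy of a fiber is a normal subgroup which is not Zariski dense, so it is trivial. Then $f$ contracts the fibers, which is absurd.

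(2) The Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} implies the following. If $A\subset\check\D$ and $A'\subset S$ are algebraic, then a component of the intersection of $A$ with the preimage of $A'$ which has dimension greater than $\dim A+\dim A'-n$ projects into a proper weakly special subvariety of $S$. Let $A$ be the Zariski closure of the image of $C$ and let $A'=f(Y)$. If $A\neq\check\D_v$, then $\dim A+\dim A'-n\leq0$. So either $C$ is contracted, or it maps into a proper weakly special subvariety, which cannot contain $f(Y)$. In both cases the leaf is algebraic.

(3) On each such leaf, choose a point $(x,v)$ such that the set $Z(v)$ is smooth at $x$. If there are uncountably many leaves, then one of the chosen points $(x,v)\in(C,v)$ is a limit of points chosen on other leaves $(C_j,v_j)$. For large $j$ we have $v_j\neq v$. After extraction, we write $v_j=v+\epsilon_ju_j$ with $\epsilon_j\to0$ and $u_j\to u\in v^\perp\setminus\{0\}$. Near $x$, choose coordinates $(t,t')$ and a trivialization in which $\sigma_v=t^k$. By Weierstrass preparation, the part of $C_j$ near $x$ is a branched cover of a fixed disc in $\{t=0\}$. Each point $x'$ of this disc is thus a limit of points $x'_j\in C_j$. Since $\sigma_{v_j}$ and its differential vanish at $x'_j$, we have at this point
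\[\epsilon_j|\sigma_{u_j}|=|\sigma_v|\leq|t|\,|\partial_t\sigma_v|=\epsilon_j|t|\,|\partial_t\sigma_{u_j}|~.\]
In the limit, $\sigma_u(x')=0$. Hence $C\subset Z(u)$, which contradicts (2).
\end{proof}

\subsection{Cycles}
\begin{definition}
A \emph{cycle} is a $\Delta$-invariant measure on $\cQ$ with values in the currents on $\tilde Y$, of the form
\[\Theta=\int_\cQ[C_v]\otimes\delta_v\,d\lambda(v)~.\]
Here $\lambda$ is a $\sigma$-finite measure, $(C_v)$ is a measurable family of effective real divisors with $C_v$ supported in $Z(v)$, and the current $T_\Theta=\int[C_v]\,d\lambda(v)$ is required to have locally finite mass.
\end{definition}

The current $T_\Theta$ descends to a closed positive current on $Y$. The measure $\kappa\wedge\Theta$ on $\tilde M$ descends to a finite measure on $M$, the \emph{mass} of $\Theta$. We say that $\Theta$ is \emph{diffuse} if the union of the algebraic leaves has mass zero. By Lemma \ref{leaves}(1), every cycle is the sum of a diffuse cycle and of a cycle lying above countably many algebraic curves.

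The \emph{Haar cycle} is obtained by taking $C_v=\Div\sigma_v$ and the invariant volume of $\cQ$ for $\lambda$. It is diffuse, since a given curve lies in $Z(v)$ only for $v$ in a proper subspace. The associated current on $Y$ is the pull-push form, which is a positive multiple of $\omega$ \cite[\S5.4]{TT}.

\begin{lemma}\label{cycles}
\begin{enumerate}
\item A sequence of cycles of bounded mass has a subsequence which converges weakly to a cycle.
\item A diffuse cycle gives mass zero to every leaf and to $M\setminus M^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extract a weak limit and disintegrate it over $\cQ$ as $\int T_v\otimes\delta_v\,d\lambda(v)$. The limit is supported in $\tilde M$. Testing against countably many forms, we see that for almost every $v$ the current $T_v$ is positive, closed and supported in $Z(v)$. By the support theorem, it is the current of an effective real divisor.

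(2) If $(C,v)$ has positive mass, then $\Theta$ dominates a fixed multiple of each of its $\Delta$-translates. A curve through the center of a ball has area bounded below in this ball, so only finitely many translates of $C$ meet a given compact set. Their union descends to a compact analytic curve of $Y$, and the leaf is algebraic. This proves the first assertion. The second follows from it and from Lemma \ref{leaves}(3).
\end{proof}

\subsection{Density of the holonomy}\label{ss:holonomy}
Consider a small flow box in $\tilde M^\circ$. It is a union of discs $P_v\times\{v\}$, where $v$ runs through a bounded open set $T\subset\cQ$ disjoint from $-T$. For $\gamma\in\Delta$, let $U_\gamma$ be the set of $v\in T\cap\gamma^{-1}T$ such that $\gamma P_v$ and $P_{\gamma v}$ lie in the same leaf. It is open, since a path in a fiber of a submersion can be pushed to the nearby fibers. The maps $\gamma:U_\gamma\to T$ form the holonomy pseudogroup.

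In the box, a cycle has the form $\int[P_v]\otimes\delta_v\,d\mu(v)$, where $\mu$ is a finite measure on $T$ preserved by these maps. Conversely, an invariant measure on $T$ spreads uniquely along the leaves which meet the translates of the box, and this gives a cycle when the mass is finite. In particular, if $\mu$ comes from a diffuse cycle, then so does almost every ergodic component of $\mu$.

A measurable family $(\rho_v)_{v\in T}$ will be called \emph{equivariant} if $\rho_{\gamma v}=\gamma_*\rho_v$ for all $\gamma$ and $\mu$-almost all $v\in U_\gamma$.

\begin{proposition}\label{borel}
The transverse measure $\mu$ of a diffuse cycle is non-atomic and has the following property.
\begin{itemize}
\item[(Z)] If $R$ is a tensor representation and $(\rho_v)$ is an equivariant family of probability measures on $\PP(R)$, then $\rho_v$ is supported in $\PP(R^{H_v})$ for $\mu$-almost every $v$.
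\end{itemize}
\end{proposition}

\begin{proof}
There are no atoms by Lemma \ref{cycles}(2). We may assume that the cycle $\Theta$ is carried by the leaves which meet the translates of the box. The family $(\rho_v)$ then attaches a measure $\rho$ to almost every leaf, in a $\Delta$-equivariant way. Consider the leafwise $1$-form
\[\beta=\int_{\PP(R)}d^c\log\|w\|^2\,d\rho([w])~.\]
It is $\Delta$-invariant, and $\beta$ and $d\beta$ are bounded. Choose $\chi\geq0$ in $C^\infty_c(\tilde Y)$ with $\sum_\gamma\chi\circ\gamma=1$. Stokes' formula on each leaf and invariance give
\[\int\chi\,d\beta\wedge\Theta=-\sum_\gamma\int(\chi\circ\gamma)\,d\chi\wedge\beta\wedge\Theta=-\sum_\gamma\int\chi\,d(\chi\circ\gamma^{-1})\wedge\beta\wedge\Theta=0~.\]
By Lemma \ref{psh}, for almost every leaf $(C,v)$ and $\rho$-almost every $[w]$, the components $w^{p,-p}$ are constant along $C$.

The conditions $w^{p,-p}\in F^p$ and $\overline{w^{p,-p}}\in F^{-p}$ on the Hodge filtration are Zariski closed in $\check\D$. By Lemma \ref{leaves}(2), they hold on $\D_v$, so the vector $w^{p,-p}$ has type $(p,-p)$ at every point of $\D_v$. Differentiating along a tangent vector $A$ to $\D_v$ gives $Aw^{p,-p}=0$. These $A$ generate the Lie algebra of $H_v$, so $H_v$ fixes $w$.
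\end{proof}

\section{Absolute continuity of invariant measures}\label{s:ac}

This section is devoted to the following statement, in which the surface $Y$ no longer appears.

\begin{theorem}\label{ac}
Let $T\subset\cQ$ be a bounded open set disjoint from $-T$. Consider countably many maps $\gamma:U_\gamma\to T$, with $U_\gamma\subset T$ open and $\gamma\in\mathrm O(V)$. Let $\mu$ be a non-atomic probability measure on $T$ which is invariant and ergodic under these maps and has property {\rm(Z)}. Then $\mu$ is absolutely continuous.
\end{theorem}

Throughout the section, points of $T$ are denoted by $x$. We fix one Hodge norm $|\cdot|$ on $V$ and write $\|\cdot\|$ for the operator norm, so that $\|g^{-1}\|=\|g\|$ for $g\in\mathrm O(V)$. Closed balls of $T$ are denoted by $\Ball(x,t)$.

\subsection{A random walk}
We replace $T$ by $T\cup-T$, the measure by its symmetrization, and the maps by the maps $-\gamma:U_\gamma\to-T$ and $-\mathrm{id}:T\to-T$. This preserves ergodicity and (Z), and each map now has disjoint source and target. By restricting to balls which cover the domains, we obtain a sequence of maps $\gamma_i$. We arrange that $\gamma_i$ is defined on $\Ball(c_i,2r_i)$, and that the balls $\Ball(c_i,r_i)$ still cover the domains.

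Let $\mathcal A$ be the set of pairs $a=(i,t)$ with $t\in[r_i,2r_i]$. Let $f_a$ be the involution of $T$ equal to $\gamma_i$ on $\Ball(c_i,t)$, to $\gamma_i^{-1}$ on the image of this ball, and to the identity elsewhere. It preserves $\mu$. We write $f_a(x)=g(a,x)x$, where $g(a,x)$ is $\gamma_i$, $\gamma_i^{-1}$ or $1$ accordingly. Choose $i$ at random with positive weights which decrease fast enough, and then $t$ uniformly. The function $\sup_x\log\|g(a,x)\|$ is then integrable, and there is $C_0$ such that, for all $x\in T$ and $t>0$,
\begin{equation}\label{cut}
\operatorname{Prob}\left\{a\mid g(a,\cdot)\text{ is not constant on }\Ball(x,t)\right\}\leq C_0t~.
\end{equation}

Let $\Omega$ be the space of sequences $b=(b_1,b_2,\dots)$ in $\mathcal A$, with the product measure. Let $\cZ=\Omega\times T$, with the measure $dz=db\,d\mu$. The map
\[\theta(b,x)=((b_2,b_3,\dots),f_{b_1}x)\]
preserves $dz$, and it is ergodic by Kakutani's random ergodic theorem. For $z=(b,x)$, we denote by $x_j$ the second coordinate of $\theta^jz$ and we set
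\[A_j(z)=g(b_j,x_{j-1})\cdots g(b_1,x)~,\quad\text{so that}\quad x_j=A_j(z)x~.\]

We first note that $\mu$ spreads out at every scale.

\begin{lemma}\label{spread}
Choose $x$ according to $\mu$, and then $\tilde x$ according to the normalized restriction of $\mu$ to $\Ball(x,r)$. The law of $\tilde x$ is at most $C\mu$, where $C$ depends only on $n$. There is $\delta>0$ such that, for all small $r$, we have $|\tilde x-x|\geq\delta r$ with probability at least $\delta$.
\end{lemma}

\begin{proof}
The density of $\tilde x$ is $\int_{\Ball(\tilde x,r)}\mu(\Ball(x,r))^{-1}d\mu(x)$. It is at most the number of sets of diameter $r$ needed to cover $\Ball(\tilde x,r)$.

If the second assertion fails, there are $r_j,\delta_j\to0$ such that $\mu(\Ball(x,\delta_jr_j))/\mu(\Ball(x,r_j))$ tends to $1$ in measure. Choose $\tilde x$ as above with the radius $\sqrt{\delta_j}\,r_j$. Since $\mu$ has no atom, $[\tilde x-x]\in\PP(V)$ is well defined. Let $\rho_{j,x}$ be its law given $x$. For $x\in U_\gamma$ and large $j$,
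\[\Ball(\gamma x,\delta_jr_j)\subset\gamma\Ball(x,\sqrt{\delta_j}\,r_j)\subset\Ball(\gamma x,r_j)~.\]
So the total variation of $\gamma_*\rho_{j,x}-\rho_{j,\gamma x}$ tends to $0$ in measure. A weak-$*$ limit of the families $(\rho_{j,x})_x$ is an equivariant family of probability measures on $\PP(x^\perp)$, which contradicts (Z).
\end{proof}

\subsection{The top Lyapunov exponent}\label{ss:lyapunov}
A measurable family of probability measures $(\nu_x)$ is \emph{stationary} if $\nu_x=\int g(a,x)^{-1}_*\nu_{f_ax}\,da$ almost everywhere. A measure on a projective space is \emph{proper} if it vanishes on every proper projective subspace.

\begin{lemma}\label{proper}
Let $R_x$ be either $x^\perp$ or its traceless symmetric square $\Sym^2_0(x^\perp)$. In a stationary family of measures on $\PP(R_x)$, almost every member is proper.
\end{lemma}

\begin{proof}
Let $k$ be the least dimension of a linear subspace charged by $\nu_x$ for a set of $x$ of positive measure. Let $m(x)$ be the supremum of the masses of the subspaces of dimension $k$. Two distinct such subspaces meet in a null set. So if $m(x)>0$, it is attained by a finite non-empty set $\mathcal W_x$ of subspaces. Stationarity gives $m(x)\leq\int m(f_ax)\,da$, and integration shows that this is an equality. By ergodicity $m$ is constant, and then $g(a,x)\mathcal W_x=\mathcal W_{f_ax}$ almost surely. Apply (Z) to the uniform measure on the lines $\Lambda^kW$, $W\in\mathcal W_x$. It shows that each $W$ is $H_x$-invariant. As $R_x$ is irreducible, $W=R_x$.
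\end{proof}

Let $\lambda_1\geq\lambda_2\geq0$ be the two largest Lyapunov exponents of $(A_j)$. They are the same on $V$ and on $x^\perp$.

\begin{proposition}\label{gap}
We have $\lambda_1>\lambda_2$.
\end{proposition}

\begin{proof}
By weak-$*$ compactness there is a stationary family $(\nu_x)$ on $\PP(x^\perp)$. The martingale $(A_j^{-1})_*\nu_{x_j}$ converges almost surely to a measure $\nu_z$, and we have $(A_1)_*\nu_z=\nu_{\theta z}$ and $\int\nu_{(b,x)}db=\nu_x$. Let $\Lambda_x$ be the law of the random measure $\nu_{(b,x)}$. The conditional law of $\nu_z$ given $x,b_1,\dots,b_j$ is $(A_j^{-1})_*\Lambda_{x_j}$, so almost surely
\begin{equation}\label{levy}
(A_j^{-1})_*\Lambda_{x_j}\longrightarrow\delta_{\nu_z}~.
\end{equation}
The set where $\Lambda_x$ is a Dirac mass is invariant and $(\nu_x)$ is equivariant on it. It is therefore null by (Z). Choose a compact set $K\subset T$ of positive measure on which $\Lambda_x$ is continuous and is not a Dirac mass, and on which its barycenter $\nu_x$ is proper.

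Take a typical $z$ and any sequence of visits of $x_j$ to $K$ along which $x_j\to x_*$ and $A_j^{-1}/\|A_j\|\to\pi$. If the $A_j$ are bounded, $\pi$ is invertible. Otherwise $\pi x_*=0$ and $\pi$ has totally isotropic image. In both cases $\pi$ is non-zero on $x_*^\perp$, so $\nu_{x_*}(\PP(\ker\pi))=0$. Passing to the limit in \eqref{levy}, we get
\begin{equation}\label{constant}
\pi_*\nu=\nu_z\quad\text{for $\Lambda_{x_*}$-almost every $\nu$}~.
\end{equation}
Since $\Lambda_{x_*}$ is not a Dirac mass, $\pi$ is not invertible, so it has rank $1$ or $2$. Accordingly, $\nu_z=\pi_*\nu_{x_*}$ is either a Dirac mass or a non-atomic measure on $\PP(P)$ for an isotropic plane $P$. By ergodicity, the same alternative holds for almost every $z$.

Suppose it is the second one. A non-atomic measure $\nu$ on $\PP(P)$ has a conformal barycenter \cite{DE}, which is a point $s(\nu)\in\PP(\Sym^2P)$ depending equivariantly on $\nu$. The laws of $s(\nu_{(b,x)})$ form a stationary family on $\PP(\Sym^2_0(x^\perp))$. By Lemma \ref{proper}, we can shrink $K$ so that these laws are defined and proper for all $x\in K$. Now \eqref{constant} says that, for $\Lambda_{x_*}$-almost every $\nu$, the point $s(\nu)$ lies in the preimage under $\Sym^2\pi$ of the line $s(\nu_z)$. This preimage is a proper subspace of $\Sym^2_0(x_*^\perp)$, because $\pi$ is injective on the plane carrying $\nu$. This is a contradiction.

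Thus $\nu_z$ is the Dirac mass at a line $\ell(z)$, and every limit $\pi$ has image $\ell(z)$. The adjoint of $A_j^{-1}$ for $B$ is $A_j$. Hence, along the visits to $K$, every limit of $A_j/\|A_j\|$ has rank one and kernel $\ell(z)^\perp$. For independent vectors $w,w'\in x^\perp$, we have $w\notin\ell(b,x)^\perp$ for almost every $b$ because $\nu_x$ is proper. Therefore
\[\log\frac{|A_jw\wedge A_jw'|}{|A_jw|^2}\longrightarrow-\infty\quad\text{along the visits to }K~.\]
Up to their initial value, these quantities are the Birkhoff sums of an integrable function for the walk on the bundle of flags $\R w\subset\R w+\R w'\subset x^\perp$. Start this walk from uniformly distributed flags and take a Ces\`aro limit of its laws. We get a stationary measure above $\mu$ for which the mean of the function is $\lambda_2-\lambda_1$. An integrable function whose Birkhoff sums tend almost surely to $-\infty$ has negative mean \cite{Kes}. Applying this to the first return map to $K$, we get $\lambda_2-\lambda_1<0$.
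\end{proof}

By Oseledets' theorem and the Cartan decomposition of $\mathrm O(V)$, we get for almost every $z=(b,x)$ an isotropic line $\xi(z)\subset x^\perp$, which depends only on the sequence $(A_j(z))$. It satisfies $A_1\xi(z)=\xi(\theta z)$. For a unit vector $s\in\xi(z)$, there are unit vectors $e_j$ such that
\begin{equation}\label{oseledets}
\frac1j\log|A_js|\longrightarrow-\lambda_1\qquad\text{and}\qquad\frac{A_j}{\|A_j\|}-B(s,\cdot)\,e_j\longrightarrow0~.
\end{equation}
The law of $\xi(\cdot,x)$ is proper in $\PP(x^\perp)$ by Lemma \ref{proper}. Note that the affine line $x+\xi(z)$ is contained in $\cQ$.

\subsection{Leafwise measures}
Let $\mathcal P$ be the measurable partition of $\cZ$ according to the values of $b$, of the sequence $(A_j(z))$, and of the affine line $x+\xi(z)$. Through the map $w\mapsto(b,x+w)$, we identify the atom of $z$ with a subset $I(z)\subset\xi(z)$, and the conditional measure of $dz$ on this atom with a measure $\mu_z$ on $I(z)$.

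Let $t(z)$ be the supremum of the $t\leq1$ such that $g(b_1,\cdot)$ is constant on $\Ball(x,t)$. By \eqref{cut}, $\log t$ is integrable, so $t(\theta^jz)=e^{-o(j)}$ almost surely. Together with \eqref{oseledets}, this shows that $I(z)$ contains a neighborhood of $0$ in $\xi(z)$.

For fixed $b$, the automorphism $f_{b_1}$ of $(T,\mu)$ carries the partition attached to $b$ to the refinement, by a finite partition, of the one attached to the shifted sequence. Hence $A_1I(z)\subset I(\theta z)$, and $(A_1)_*\mu_z$ is proportional to the restriction of $\mu_{\theta z}$ to $A_1I(z)$. The sets $A_j^{-1}I(\theta^jz)$ increase, and by Poincar\'e recurrence they eventually contain any bounded interval. So the measures $(A_j^{-1})_*\mu_{\theta^jz}$ glue, after rescaling, to a Radon measure $\eta_z$ on $\xi(z)$. It is defined up to a scalar and has $0$ in its support. On a set of full measure:
\begin{itemize}
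\item[(a)] $(A_1)_*\eta_z\propto\eta_{\theta z}$, and $\mu_z$ is proportional to the restriction of $\eta_z$ to $I(z)$;
\item[(b)] if $z=(b,x)$ and $\tilde z=(b,x+w)$ lie in the same atom, then $\eta_{\tilde z}$ is proportional to the translate of $\eta_z$ by $-w$.
\end{itemize}
For $w\in\xi(z)\setminus\{0\}$, we denote by $\eta_{z,w}$ the measure on $\R$ which corresponds to $\eta_z$ under $t\mapsto tw$. We normalize it by the integral of a fixed bump function at $0$, and we metrize the vague topology on such measures.

\subsection{The exponential drift}\label{ss:drift}

\begin{proposition}\label{drift}
For almost every $z$, the measure $\eta_z$ is proportional to its translate by some non-zero vector of $\xi(z)$.
\end{proposition}

\begin{proof}
By ergodicity, we may assume for contradiction that this fails almost everywhere. We will move two very close points along one random path and back along another. The lengths of the paths are chosen so that the leafwise measures do not change, while the points drift apart along $\xi$.

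\emph{Step 1: the two paths.} For $w\in\xi(z)$, set $|w|_z=\sum_{j\geq0}|A_jw|$. The function $\tau(z)=\log(|w|_z/|A_1w|_{\theta z})$ satisfies $0<\tau\leq\log(1+\|A_1\|)$. Endow the space of pairs $(z,w)$, $w\in\xi(z)\setminus\{0\}$, with the product of $dz$ and of the Haar measure of $\R^\times$. The subset
\[\cY=\{(z,w)\mid|A_1w|_{\theta z}<1\leq|w|_z\}\]
has finite measure, which we normalize to a probability $\beta$. Under $\beta$, the point $z$ has a density proportional to $\tau$.

Now add a second sequence $a\in\Omega$. The map $(a,z,w)\mapsto(b_1a,\theta z,A_1w)$ is invertible, preserves the measure, commutes with the dilations of $w$, and has $\Omega\times\cY$ as a fundamental domain. The dilation by $e^{-L}$, for $L>0$, therefore induces a measure preserving transformation of $\Omega\times\cY$. Since the $f_a$ are involutions, it sends $(a,z_*,w_*)$, where $z_*=(b,x_*)$, to $(a'',z,w)$, where
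\[P=A_p(a,x_*),\quad z=(a_p\cdots a_1b,\,x),\quad x=Px_*,\quad w=e^{-L}Pw_*,\quad a''=(a_{p+1},a_{p+2},\dots)~.\]
Here $p\geq0$ is the only integer for which $(z,w)\in\cY$.

Choose $(z_*,w_*)$ with law $\beta$, and independently $a,a'\in\Omega$. Define $p,P,z,x,w$ from $a$ as above, and $p',P',z',x',w'$ from $a'$. Both $(z,w)$ and $(z',w')$ have law $\beta$. We have $\theta^pz=z_*=\theta^{p'}z'$, and (a) gives
\begin{equation}\label{same}
\eta_{z',w'}=\eta_{z,w}~.
\end{equation}
As $L\to\infty$, the integers $p,p'$ tend to infinity. From now on, limits and $o(1)$ terms are taken in probability as $L\to\infty$.

\emph{Step 2: estimates along the paths.} Let $s\in\xi(a,x_*)$ and $s'\in\xi(a',x_*)$ be unit vectors. By properness, $B(s,w_*)$, $B(s',w_*)$ and $B(s,s')$ are almost surely non-zero. The law of $w$ does not depend on $L$. So \eqref{oseledets} shows that $e^{-L}\|P\|$ and its inverse are bounded in probability, and that
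\[e^{-L}P=\frac{B(s,\cdot)}{B(s,w_*)}\,w+o(1),\qquad e^{-L}P^{-1}=\frac{B(w,\cdot)}{B(s,w_*)}\,s+o(1)~.\]
The second formula is the adjoint of the first. The same holds for $P'$, hence
\begin{equation}\label{product}
e^{-2L}P'P^{-1}=c\,B(w,\cdot)\,w'+o(1),\qquad c=\frac{B(s,s')}{B(s,w_*)B(s',w_*)}~.
\end{equation}

Given $K>1$, call an integer $q$ \emph{admissible} for a point of $\cZ$ if, at this point,
\[\|A_q\|\geq e^L/K\qquad\text{and}\qquad\sum_{j\leq q}\|A_j\|\leq Ke^L~.\]
A point has at most $K^2$ admissible integers. We claim that $p$ is admissible for both $(a,x_*)$ and $z$, with probability as close to $1$ as we wish if $K$ is large, uniformly for large $L$. Indeed, let $N(a,b,x)$ be the supremum over $j$ of $\|A_j(a,x)\|/|A_j(a,x)s_b|$, where $s_b\in\xi(b,x)$ is a unit vector. It is finite almost everywhere, by \eqref{oseledets} and properness. Since $A_j(z)P=A_{p-j}(a,x_*)$ for $j\leq p$, and $|Ps|\geq\|P\|^{-1}$, we have
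\begin{align*}
\sum_{j\leq p}\|A_j(a,x_*)\|&\leq N(a,b,x_*)\,e^L|w|_z/|w_*|~,\\
\sum_{j\leq p}\|A_j(z)\|&\leq N(a_p\cdots a_1b,a'',x)\,|s|_{(a,x_*)}\|P\|~.
\end{align*}
Apart from $e^L$ and $\|P\|$, each factor on the right has a law independent of $L$. This proves the claim, which also holds with primes.

\emph{Step 3: a nearby point.} Let $\epsilon>0$ and $r=\epsilon e^{-2L}$. Given all the previous variables, choose $\tilde x=x+u$ in $\Ball(x,r)$ as in Lemma \ref{spread}. The law of $x$ is a fixed measure equivalent to $\mu$. So $|u|\geq\delta r$ with probability at least some $4\delta_1>0$, independent of $\epsilon$ and of the large $L$. Given $x$, the vectors $u$ and $w$ are independent, the direction of $u$ is $O(r)$-close to $x^\perp$, and that of $w$ has a proper law in $\PP(x^\perp)$. Hence $|u|/|B(w,u)|$ is bounded in probability.

We can thus fix $K$, independent of $\epsilon$, so that the following hold together with probability at least $3\delta_1$ for large $L$:
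\begin{itemize}
\item $|u|\geq\delta r$ and $|B(w,u)|\geq|u|/K$;
\item $|c|$, $|w|$, $|w'|$ and $\tau(z)$ lie in $[1/K,K]$;
\item $p$ is admissible for $(a,x_*)$ and $z$, and $p'$ is admissible for $(a',x_*)$ and $z'$.
\end{itemize}

Run two given points $y,\tilde y\in T$ with the same random letters. By summing the conditional probabilities \eqref{cut}, we see that the following event has probability at most $C_0t$: their matrices first differ at a step $j+1$ such that $\sum_{i\leq j}\|A_i\|\,|\tilde y-y|\leq t$. We apply this to $x,\tilde x$ and the letters of $z$, with $t=Ke^Lr\to0$; this is allowed because $z$ has bounded density on $\{\tau\leq K\}$. We then apply it to $x_*,P^{-1}\tilde x$ and the letters $a'$, with $t=K^2\epsilon$.

Fix $\epsilon$ with $C_0K^2\epsilon<\delta_1/2$. We obtain an event $\cE_L$ of probability at least $2\delta_1$, on which the three conditions above hold and the nearby point uses the same matrices as the original one along both paths. On $\cE_L$, let $\tilde z$, $\tilde z_*$, $\tilde z'$ be the points of $\cZ$ with the same letters as $z$, $z_*$, $z'$, and with positions
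\[\tilde x,\qquad\tilde x_*=P^{-1}\tilde x,\qquad\tilde x'=P'P^{-1}\tilde x~.\]
Then $\theta^p\tilde z=\tilde z_*=\theta^{p'}\tilde z'$.

\emph{Step 4: the laws of the nearby points.} We claim that, restricted to $\cE_L$, the laws of $\tilde z$, $\tilde z_*$ and $\tilde z'$ are bounded by a multiple of $dz$ independent of $L$. By Lemma \ref{spread} and the bound on $\tau$, the law of $(\tilde z,a')$ is at most $C\,dz\,da'$. For a fixed value of $p$, the change of variables $\tilde z\leftrightarrow(a_1,\dots,a_p,\tilde z_*)$ preserves the measures. On $\cE_L$, the integer $p$ is admissible for $(a,\tilde x_*)$, which leaves at most $K^2$ values for given $(a,\tilde z_*)$. Summing over $p$, we find that the law of $(\tilde z_*,a')$ is at most $CK^2dz\,da'$. Similarly, for fixed $p'$, the change of variables $(a'_1,\dots,a'_{p'},\tilde z_*)\leftrightarrow\tilde z'$ preserves the measures, and $p'$ is admissible for $\tilde z'$. So the law of $\tilde z'$ is at most $CK^4dz$.

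\emph{Step 5: conclusion.} By Lusin's theorem and Step 4, there is a compact set $\cK\subset\cZ$ with the following properties. The functions $A_j$ are locally constant on $\cK$, and $\xi$ and $(z,w)\mapsto\eta_{z,w}$ are continuous over $\cK$. Property (b) holds on $\cK$, and no $\eta_z$ with $z\in\cK$ is proportional to a non-trivial translate of itself. Finally, with probability at least $\delta_1$, the event $\cE_L$ holds and the six points $z,z_*,z',\tilde z,\tilde z_*,\tilde z'$ lie in $\cK$.

On this event, $\tilde x-x$ and $\tilde x_*-x_*$ tend to $0$. Choose $\tilde w_*\in\xi(\tilde z_*)$ with $\tilde w_*-w_*\to0$, and set $\tilde w=e^{-L}P\tilde w_*$ and $\tilde w'=e^{-L}P'\tilde w_*$. Since $\|P\|,\|P'\|\leq Ke^L$, we have $\tilde w-w\to0$ and $\tilde w'-w'\to0$. By (a), $\eta_{\tilde z',\tilde w'}=\eta_{\tilde z,\tilde w}$ almost surely. By continuity and \eqref{same}, the distance between $\eta_{\tilde z',\tilde w'}$ and $\eta_{z',w'}$ tends to $0$. Moreover \eqref{product} gives
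\[\tilde x'-x'=tw'+o(1),\qquad\text{with}\quad\delta\epsilon K^{-2}\leq|t|\leq\epsilon K^2~.\]

Along a sequence $L\to\infty$, pick outcomes for which all these errors tend to $0$, and extract limits, which we denote by the same letters. We get points $z'=(b',x')$ and $\tilde z'=(b',x'+tw')$ of $\cK$, with $tw'\neq0$ and $\eta_{\tilde z',w'}=\eta_{z',w'}$. Since $p'\to\infty$, they have the same matrices $A_j$ for all $j$, so they lie in the same atom of $\mathcal P$. By (b), $\eta_{z'}$ is proportional to its translate by $tw'$. This contradicts the choice of $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ac}]
The translations which preserve $\eta_z$ up to a scalar form a closed subgroup $\Sigma_z\neq0$ of $\xi(z)$, and $A_1\Sigma_z=\Sigma_{\theta z}$. If $\Sigma_z$ were discrete, the length of its generator would tend to $0$ along the orbit of $z$, contradicting Poincar\'e recurrence. So $\Sigma_z=\xi(z)$ almost surely, and $\eta_z$ is equivalent to the Lebesgue measure. Thus, for almost every $b$, the measure $\mu$ is an integral of absolutely continuous measures on the lines $x+\xi(b,x)$.

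We conclude in a chart of $\cQ$. Alberti and Marchese \cite[Theorem 1.1]{AM} prove that every Lipschitz function is differentiable $\mu$-almost everywhere along the \emph{decomposability bundle} of $\mu$. By definition, this bundle contains almost everywhere the directions of any such decomposition of $\mu$ along curves. It therefore contains $\xi(b,x)$ for almost every $(b,x)$, and by properness it is the whole tangent space $x^\perp$. De Philippis and Rindler \cite[Theorem 1.14]{DPR} prove that a Radon measure for which every Lipschitz function is differentiable almost everywhere is absolutely continuous.
\end{proof}

\section{Ergodicity of the Haar cycle}\label{s:ergodic}

In this section, we return to the surface $Y$ and prove the following.

\begin{theorem}\label{ergodic}
Let $h:\tilde M^\circ\to\{0,1\}$ be measurable, $\Delta$-invariant and constant on leaves. Then $h$ is constant Lebesgue almost everywhere.
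\end{theorem}

Locally, $h$ is a function of $v$ alone. If it were smooth, its derivative in the direction $\cL_x\subset V_\C$ would be a leafwise holomorphic section of $\cL^{-1}$, and would vanish by the Bochner formula. We apply this argument to a regularization of $h$.

We extend $h$ by setting $h(x,tv)=h(x,v)$ for $t>0$. The operators $d$, $\bar\partial$ and $\nabla$ act on $x\in\tilde Y$ with $v$ fixed. Distances in $\tilde Y$ and norms of forms are taken with respect to $\kappa$. If $\alpha$ is an invariant $4$-form in $x$ depending on $v$, we write $\iint\alpha$ for the integral of $\alpha\,dv$ over $\Delta\backslash(\tilde Y\times V)$. Stokes' formula holds for this integral because $\Delta$ preserves $dv$. We fix a small $r>0$ and set
\[\rho=r^{2/3}~.\]
The constants implied by $\lesssim$ and $O$ do not depend on $r$.

\subsection{Extension to a tube}
\begin{lemma}\label{sard}
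Let $\Omega\subset\tilde Y$ and $\cK\subset V$ be compact, and let $0<t\leq1$.
\begin{enumerate}
\item The set of $v\in\cK$ such that $|\sigma_v|+|\nabla\sigma_v|\leq t$ somewhere on $\Omega$ has measure $O(t^2)$.
\item Uniformly in $v$, we have $\int_{\Omega\cap\{|\sigma_v|\leq t\}}|\nabla\sigma_v|^2\kappa^2=O(t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is a small closed ball, on which $\sigma_v$ is given by a holomorphic function $s_v$. We may also assume that there is a plane $V_0\subset V$ such that $u\mapsto s_u(x)$ is an isomorphism $V_0\to\C$ for every $x\in\Omega$.

(1) For $v_1$ in a bounded part of a complement of $V_0$, define $\phi:\Omega\to V_0$ by $s_{v_1+\phi(x)}(x)=0$. If $v=v_1+u$ with $u\in V_0$ satisfies the inequality at $x$, then $|u-\phi(x)|\leq Ct$ and $|d\phi(x)|\leq Ct$. As $v_1$ and $t$ vary, the sets $\{|d\phi|\leq Ct\}$ form a compact subanalytic family. In such a family, the number of connected components and their diameters for the path metric are bounded \cite{Tei}. So $u$ lies in a bounded number of discs of radius $O(t)$, and we integrate over $v_1$.

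(2) This follows from the coarea formula for $s_v$, because the curves $\{s_v=c\}$ belong to a finite dimensional linear system and so have bounded area in $\Omega$.
\end{proof}

For a large constant $K$, consider the function
\[D(x,v)=\inf_{x'\in\tilde Y}\left(\operatorname{dist}(x,x')+\frac{|\sigma_v(x')|+|\nabla\sigma_v(x')|}{K\rho}\right).\]
It is $\Delta$-invariant and $1$-Lipschitz in $x$. Suppose that $D(x,v)>2$ and $|\sigma_v(x)|<100\rho$. Within distance $1$ of $x$, we have $|\nabla\sigma_v|\geq(K-100)\rho$ wherever $|\sigma_v|\leq100\rho$. If $K$ is large enough, the descending gradient line of $|\sigma_v|$ issued from $x$ therefore reaches $Z(v)$ within distance $1/2$. Its endpoint $e(x,v)$ depends continuously on $x$, and $\nabla\sigma_v\neq0$ there. Thus $h(e(x,v),v)$ is locally constant in $x$. We set
\[F(x,v)=h(e(x,v),v)\,\chi_1(D(x,v))\,\chi_2(|\sigma_v(x)|/\rho)\,\chi_3(B(v,v))~.\]
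Here the $\chi_i$ are smooth functions with values in $[0,1]$. The function $\chi_1$ is $0$ on $[0,3]$ and $1$ on $[4,\infty)$, the function $\chi_2$ is $1$ on $[0,50]$ and $0$ on $[99,\infty)$, and $\chi_3$ is supported in $(1/2,2)$ and equals $1$ near $1$.

The function $F$ is invariant, supported in $\{\|v\|\leq2\}$ and Lipschitz in $x$. We have $|dF|\lesssim\rho^{-1}$ everywhere, and $|dF|\lesssim\one_{D\leq4}$ where $|\sigma_v|\leq50\rho$. Let $\cE$ be the set of $(x,v)$ such that $\|v\|\leq3$ and $D(x,v')\leq4$ for some $v'$ with $\|v'-v\|\leq\rho$. The two parts of Lemma \ref{sard} give
\begin{equation}\label{bad}
\rho^{-2}\iint_{\cE\cap\{|\sigma_v|\leq40\rho\}}|\nabla\sigma_v|^2\kappa^2\lesssim\rho^2~.
\end{equation}

\subsection{A Bochner inequality}
We identify $V$ with its dual by means of $B$. For a symbol $p(x,\eta)$, let $\Op(p)$ be the corresponding Fourier multiplier in the variable $v$, with $x$ fixed. We use the standard kernel estimates \cite[Chapter VI, \S4]{Ste} for symbols $p_0(r\eta)$, where $p_0$ stays in a bounded set of symbols of order at most $0$:
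\begin{itemize}
\item the kernel $\mathsf k$ satisfies $\int\|u\|\,|\mathsf k(u)|\,du\lesssim r$;
\item it is bounded in $L^1$ if the order is negative;
\item for $\|u\|\geq r$ and every $N$, we have $|\mathsf k(u)|\lesssim r^{-n-2}(r/\|u\|)^N$.
\end{itemize}
Since $r/\rho=r^{1/3}$, we may treat these kernels as if they were supported in $\{\|u\|\leq\rho/10\}$. The resulting errors are $O(r^N(1+\|v\|)^{-N})$ for every $N$, and we omit them.

Consider the symbols
\[k=(1+r^2\|\eta\|^2)^{-2/3},\qquad m=\frac{\bar\partial k}k=-\frac23\cdot\frac{r^2\,\bar\partial\|\eta\|^2}{1+r^2\|\eta\|^2}~,\]
where $\|\eta\|$ is the Hodge norm at $x$. By \eqref{basic},
\[\{\bar\partial\|\eta\|^2\}=|\sigma_\eta|^2\{\nabla\sigma_\eta\}\leq8\|\eta^-\|^2\|\eta^+\|^2\omega\leq2\|\eta\|^4\omega~,\]
and therefore
\begin{equation}\label{margin}
\{m\}\leq\tfrac89\,\omega~.
\end{equation}
The exponent $2/3$ in $k$ is small enough for this constant to be less than $1$, and large enough for $k\sigma_\eta$ to have negative order. The regularized derivative of $h$ is the section
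\[g=\Op(k\sigma_\eta)F\]
of $\cL^{-1}$. It is Lipschitz in $x$. Since $\sigma_\eta$ is holomorphic, $\bar\partial g=\Op(m)g+\Op(k\sigma_\eta)\bar\partial F$. On $\{|\sigma_v|\leq40\rho\}$ we thus have
\begin{equation}\label{gbounds}
|g|+|\nabla g|\lesssim r^{-1}\one_{\|v\|\leq3},\qquad\bar\partial g=\Op(m)g+O(r^{-1}\one_\cE)~.
\end{equation}
For $\rho\leq t\leq9\rho$, set
\[I(t)=t^{-2}\iint_{|\sigma_v|\leq t}|g|^2\,\omega\wedge\{\nabla\sigma_v\}~.\]
Lemma \ref{sard}(2) gives the trivial bound $I(t)\lesssim r^{-2}$.

\begin{proposition}\label{bochner}
We have $I(\rho)\lesssim r^{-2/3}$.
\end{proposition}

\begin{proof}
It suffices to prove that, for $t\in\{\rho,3\rho\}$,
\begin{equation}\label{iterate}
I(t)\lesssim(r/\rho)^2I(3t)+(\rho/r)^2~.
\end{equation}
Indeed, $(r/\rho)^2=r^{2/3}$, so this gives $I(3\rho)\lesssim r^{-4/3}$ and then $I(\rho)\lesssim r^{-2/3}$.

Let $\ell$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Set $\lambda(s)=\int_s^\infty\ell^2$, $s=|\sigma_v|^2/t^2$, and
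\[\varphi^+=t^{-2}\ell(s)^2\{\nabla\sigma_v\},\qquad\varphi=\varphi^+-\lambda(s)\,\omega~.\]
The form $\varphi$ is closed, since it equals $-d(\lambda(s)d^c\log s)$ outside $Z(v)$. As $\cL^{-1}$ has Chern form $-\omega$, Stokes' formula applied to $\langle\nabla g,g\rangle\wedge\varphi$ gives
\[\iint\left(|g|^2\omega+\{\nabla^{1,0}g\}-\{\bar\partial g\}\right)\wedge\varphi=0~.\]
Put $J^2=\iint|g|^2\omega\wedge\varphi^+\geq I(t)$. The term $\lambda(s)\omega$ contributes $O(\rho^2/r^2)$, by \eqref{gbounds} and because $\{|\sigma_v|\leq2t,\ \|v\|\leq3\}$ has measure $O(\rho^2)$. Using also \eqref{bad}, we get
\begin{equation}\label{J}
J\leq\left(\iint\{\Op(m)g\}\wedge\varphi^+\right)^{1/2}+O(\rho/r)~.
\end{equation}

Fix a point $x$ where $\omega$ is positive definite, as it is almost everywhere. Choose a unit vector of $\cL_x$ and $(1,0)$-forms $\theta_1,\theta_2$ at $x$ such that $\omega=\{\theta_1\}+\{\theta_2\}$. Write $\nabla\sigma_v=a_1(v)\theta_1+a_2(v)\theta_2$ and $m=m_1\bar\theta_1+m_2\bar\theta_2$. The map $a=(a_1,a_2)$ is linear, and $|a(v)|\leq2\|v\|$ by \eqref{basic}. The $m_j$ are symbols of order $0$ in $r\eta$, uniformly in $x$. With $w(v)=t^{-1}\ell(s)(\bar a_2,-\bar a_1)$, we have
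\[\omega\wedge\varphi^+=|w|^2\,\frac{\omega^2}2,\qquad\{\Op(m)g\}\wedge\varphi^+=\Big|\sum_jw_j\Op(m_j)g\Big|^2\,\frac{\omega^2}2~.\]
We write
\[\sum_jw_j\Op(m_j)g=\sum_j\Op(m_j)(w_jg)+\sum_j[w_j,\Op(m_j)]\,g~.\]
By Plancherel's formula and \eqref{margin}, the norm in $L^2(V)$ of the first sum is at most $\sqrt{8/9}$ times that of $|w|g$. For the commutators, note that if $\|v-v'\|\leq\rho/10$, then
\[|w(v)-w(v')|\lesssim\|v-v'\|\left(\rho^{-2}|a(v')|+\rho^{-1}\right)\one_{|\sigma_{v'}|\leq3t}~.\]
By Young's inequality, the norm of the second sum is at most a constant times
\[r\left\|\left(\rho^{-2}|a|+\rho^{-1}\right)\one_{|\sigma_v|\leq3t}\,g\right\|_{L^2(V)}.\]
By \eqref{gbounds}, the term $\rho^{-1}$ contributes $O(1)$. Integrating over $x$ and using \eqref{J}, we obtain
\[J\leq\sqrt{8/9}\,J+O\left((r/\rho)\sqrt{I(3t)}\right)+O(\rho/r)~,\]
which implies \eqref{iterate}.
\end{proof}

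\subsection{Proofs of Theorems \ref{ergodic} and \ref{classification}}
\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $(x_0,v_0)\in\tilde M^\circ$ lie on a non-algebraic leaf, with $f$ an immersion at $x_0$. We show that $h$ is almost everywhere constant near this point. We work in a small neighborhood $\Omega\times O$ of it in $\tilde Y\times V$, which we shrink finitely many times, independently of $r$.

In this neighborhood $h(x,v)=h_0(v)$ whenever $\sigma_v(x)=0$, where $h_0:V\to\{0,1\}$ has compact support and is locally invariant under dilations near $v_0$. On $\{|\sigma_v|\leq\rho\}\setminus\cE$, the section $g$ coincides with $g_0=\Op(k\sigma_\eta)h_0$, and $|g_0|\lesssim r^{-1}$ everywhere. Moreover $\omega\wedge\{\nabla\sigma_v\}$ is comparable to $\kappa^2$. Proposition \ref{bochner} and \eqref{bad} give
\[\rho^{-2}\int_O\int_{\Omega\cap\{|\sigma_v|\leq\rho\}}|g_0|^2\,\kappa^2\,dv\lesssim r^{-2/3}~.\]
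Let $(P_t)$ be the heat semigroup of a fixed Euclidean structure on $V$, and let $h_r=P_{r^2}h_0$. Let $\zeta_x\in\cL_x\subset V_\C$ be a unit vector. The derivative $\partial_{\zeta_x}h_r$ is obtained from $g_0$ by a multiplier whose symbol is a Schwartz function of $r\eta$. So the same bound holds for $\partial_{\zeta_x}h_r$, on $\{|\sigma_v|\leq\rho/2\}$.

By Lemma \ref{leaves}(2), there are points $x_1,\dots,x_{n+1}\in\Omega$ on the leaf such that the $\zeta_{x_i}$ form a basis of $v_0^\perp\otimes\C$. For $v$ close to $v_0$, the set $\{|\sigma_v|\leq\rho/2\}$ has volume $\gtrsim\rho^2$ in a fixed small neighborhood of each $x_i$. In the remaining direction, the radial derivative of $h_r$ is bounded on $O$, by homogeneity of $h_0$ and an integration by parts. Consequently
\[\|\grad h_r\|_{L^2(O)}\lesssim r^{-1/3}~.\]
Since $\partial_rh_r=2r\Div P_{r^2/2}\grad h_{r/\sqrt2}$, we also have $\|\partial_rh_r\|_{L^2(O)}\lesssim r^{-1/3}$, hence $\|h_r-h_0\|_{L^2(O)}\lesssim r^{2/3}$. For a small vector $u$, take $r=|u|$. As $h_0$ takes its values in $\{0,1\}$, we get
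\[\int_O|h_0(v+u)-h_0(v)|\,dv=\int_O|h_0(v+u)-h_0(v)|^2\,dv\lesssim|u|^{4/3}=o(|u|)~.\]
So the distributional gradient of $h_0$ vanishes near $v_0$, as claimed.

The set of points of $M$ near which $h$ is not almost everywhere constant is closed. By the above and Lemma \ref{leaves}(1), it is contained in the union of $M\setminus M^\circ$ and of the parts of $M$ above countably many algebraic curves. It thus has Hausdorff codimension at least $2$, and its complement in $M$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}]
A diffuse cycle is carried by $M^\circ$, by Lemma \ref{cycles}. In each flow box, Proposition \ref{borel} and Theorem \ref{ac} apply to almost every ergodic component of its transverse measure. This measure is therefore absolutely continuous. So the cycle has a density with respect to the Haar cycle, and this density is $\Delta$-invariant and constant along almost every leaf. By Theorem \ref{ergodic}, applied to its level sets, it is constant.
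\end{proof}

\section{Applications}\label{s:applications}

In this section, we apply Theorem \ref{classification} to limits of closed leaves. We first treat the surface $Y$, and then pass to higher dimensions by taking linear sections.

\subsection{Equidistribution of Noether--Lefschetz curves}
Let $(C_k,v_k)$ be a sequence of leaves, where each $v_k$ is proportional to a rational vector. The image of $C_k$ in $Y$ is an irreducible algebraic curve $Z_k$. We assume that these curves are pairwise distinct.

\begin{theorem}\label{surface}
The currents $[Z_k]/\int_{Z_k}\omega$ converge to $\omega/\int_Y\omega^2$.
\end{theorem}

Let $\mathcal O_k$ be the $\Delta$-orbit of $(C_k,v_k)$. Since $\Delta v_k$ is discrete and closed, we can define a cycle of mass one by
\[\Theta_k=\frac1{N_k}\sum_{(C,v)\in\mathcal O_k}[C]\otimes\delta_v~,\]
for a suitable $N_k>0$. Its current on $Y$ is $[Z_k]/\int_{Z_k}\kappa$. For a subset $A\subset V$, we denote by $T_k^A$ the current $N_k^{-1}\sum[C]$ on $\tilde Y$, where the sum is over the $(C,v)\in\mathcal O_k$ with $v\in A$. These currents have locally bounded mass. By a \emph{limit} we will mean a limit along a subsequence.

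We have to show that no mass accumulates along a curve. Let $E\subset\tilde Y$ be an irreducible component of the preimage of an irreducible algebraic curve which is not contracted by $f$. The subspace
\[W_E=\{v\in V\mid\sigma_v=0\text{ on }E\}\]
is positive definite. We treat separately the leaves with $v\notin W_E$ and those with $v\in W_E$.

\begin{lemma}\label{nonexact}
No limit of $T_k^{V\setminus W_E}$ gives mass to $E$.
\end{lemma}

\begin{proof}
Let $v'$ denote the projection of $v$ to $W_E^\perp$. After extraction, the currents $N_k^{-1}\sum_{v\notin W_E}\phi([v'])[C]$ converge for every continuous function $\phi\geq0$ on $\PP(W_E^\perp)$. The limit is closed and positive, so its restriction to $E$ is a multiple of $[E]$. This multiple is additive in $\phi$, and defines a finite measure $\nu$ on $\PP(W_E^\perp)$, invariant under the stabilizer $\Delta_E$ of $E$. We must show that $\nu=0$.

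The form $\int d^c\log\|u\|^2d\nu([u])$ descends to the normalization of $\Delta_E\backslash E$, which is a compact Riemann surface. By Stokes' formula and Lemma \ref{psh}, the Hodge components of $\nu$-almost every $u$ are constant along $E$. As $u\notin W_E$, the component $u^{1,-1}$ is non-zero, and it spans $\cL$. If $\nu\neq0$, the period map is thus constant on $E$, contrary to our assumption.
\end{proof}

\begin{lemma}\label{exact}
Let $W\subset V$ be a positive definite subspace. Every limit $T^W$ of $T_k^W$ satisfies $\omega\wedge T^W=0$.
\end{lemma}

\begin{proof}
Take a counterexample $W$ of minimal dimension. Since the vectors $v$ which occur are proportional to rational vectors, $W$ has a basis $w_1,\dots,w_l$ of rational vectors. Extract a subsequence along which $T_k^W\to T^W$ with $\omega\wedge T^W\neq0$, and $\Theta_k\to\Theta$.

The part of $\Theta_k$ with $v\in W$ has its limits dominated by the restriction of $\Theta$ to $\{v\in W\}$. By Theorem \ref{classification}, the diffuse part of $\Theta$ gives no mass to this set. So $T^W$ is carried by the preimages of countably many algebraic curves, and we can write $T^W=\sum a_E[E]$. Suppose that $a_E>0$ and that $E$ is not contracted. By Lemma \ref{nonexact}, the limits of $T_k^{W\cap W_E}$ give mass to $E$, so $W\subset W_E$ by minimality. Thus $\omega\wedge T^W$ is supported on the zero set of
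\[\psi=|\sigma_{w_1}|^2+\dots+|\sigma_{w_l}|^2~.\]

Let $\Delta_W\subset\Delta$ be the pointwise stabilizer of $W$ and let $Y_W=\Delta_W\backslash\tilde Y$. The currents $T_k^W$ and the function $\psi$ descend to $Y_W$. Moreover $\psi$ is proper on $Y_W$, by \eqref{basic}, because $Y$ is compact and the orbits $\Delta w_i$ are discrete and closed. In particular $\{\psi=0\}$ contains only finitely many irreducible curves of $Y_W$. Since the $Z_k$ are distinct, it contains no component of $T_k^W$ for large $k$. On each of these components, we have $dd^c\log\psi\geq\omega$ in the sense of currents.

Let $\Lambda$ be a smooth function on $(0,\infty)$, equal to $\log$ on $(0,1]$ and to $0$ on $[2,\infty)$. Since $\psi$ is pulled back from $\D$, we have $dd^c\Lambda(\psi)\geq-C\omega$ on the compact set $\{1\leq\psi\leq2\}$. Stokes' formula gives
\[0=\int_{Y_W}dd^c\Lambda(\psi)\wedge T_k^W\geq\int_{\psi<1}\omega\wedge T_k^W-C\int_{1\leq\psi\leq2}\omega\wedge T_k^W~.\]
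The last integral tends to $0$. The lower limit of the previous one is at least $\int_{Y_W}\omega\wedge T^W>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
Let $\Theta$ be a limit of $\Theta_k$. By Lemmas \ref{nonexact} and \ref{exact}, the current $T_\Theta$ gives no mass to the curves which are not contracted by $f$. Theorem \ref{classification} then gives $T_\Theta=c\,\omega+[N]$, where $c\geq0$ and $N$ is an effective real combination of the finitely many contracted curves. We have $Z_k\cdot N\geq0$ for large $k$, and $\omega\cdot N=0$. Hence $N^2\geq0$. Since $\int_Y\omega^2>0$, the Hodge index theorem forces $N=0$. The constant $c$ is now determined by the total mass, and it is positive. So $[Z_k]/\int_{Z_k}\kappa$ converges to $c\,\omega$, and the theorem follows by renormalizing.
\end{proof}

\begin{remark}
The proof shows that $\Theta_k$ converges to the normalized Haar cycle. Thus the Hodge classes carried by the single curve $Z_k$ are equidistributed in the sphere bundle $M$.
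\end{remark}

\subsection{Proof of Theorem \ref{main}}\label{ss:slicing}
Embed the Baily--Borel compactification in a projective space by a power $\cL^{\otimes a}$, and let $\Pi$ be a very general linear subspace of codimension $d-2$. By assumption, $\Pi$ does not meet $\overline X\setminus X$. By Bertini's theorem, $X\cap\Pi$ is a reduced irreducible projective surface, and the $Z_k\cap\Pi$ are distinct reduced irreducible curves. The surface is Hodge generic, because the Hodge locus of $X$ is a countable union of proper subvarieties.

Let $Y$ be a resolution of $X\cap\Pi$. An irreducible curve of $Y$ which dominates $Z_k\cap\Pi$ is the image of a leaf whose vector is proportional to a rational one. We have $\int_{Z_k\cap\Pi}\omega=a^{d-2}\deg Z_k$ and $\int_{X\cap\Pi}\omega^2=a^{d-2}\deg X$. So Theorem \ref{surface} gives, for every smooth $(1,1)$-form $\beta$ with compact support on $S$,
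\[\frac1{\deg Z_k}\int_{Z_k\cap\Pi}\beta\longrightarrow\frac1{\deg X}\int_{X\cap\Pi}\omega\wedge\beta~.\]
The left-hand side is bounded independently of $k$ and $\Pi$, because $\beta$ is bounded by a multiple of $\omega$.

Choose $d-2$ Hermitian forms on the ambient vector space, with Fubini--Study forms $\omega_1,\dots,\omega_{d-2}$. Take for $\Pi$ the intersection of independent random hyperplanes, distributed according to the corresponding unitarily invariant measures. By Crofton's formula and dominated convergence, the theorem holds for $\alpha=\beta\wedge\omega_1\wedge\dots\wedge\omega_{d-2}$. At each point, the Fubini--Study forms span the $(1,1)$-forms. By a partition of unity, every $(d-1,d-1)$-form with compact support on $S$ is therefore a finite sum of such products.\qed

\subsection{Density and positivity}
\begin{proof}[Proof of Corollary \ref{density}]
Suppose that infinitely many Noether--Lefschetz divisors avoid a non-empty open set $U\subset X$. Choose $\phi\geq0$ in $C_c^\infty(S)$ whose restriction to $X$ is non-zero and supported in $U$. Theorem \ref{main} with $\alpha=\phi\,\omega^{d-1}$ gives $\int_X\phi\,\omega^d=0$, which is absurd.
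\end{proof}

\begin{proof}[Proof of Corollary \ref{ample}]
Since $X$ is a compact submanifold, its smooth forms extend to $S$. By Theorem \ref{main}, the classes $[Z_k]/\deg Z_k$ converge in $H^2(X,\R)$ to $c_1(\cL)/\deg X$, for every sequence of distinct Noether--Lefschetz divisors. This class is ample, and the ample cone is open in the real N\'eron--Severi space. This proves the first assertion. The second follows by taking squares.
\end{proof}

\end{document}
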